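\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ptwo}{\mathbb{P}^2}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\rcal}{\mathcal{R}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\bcal}{\mathcal{B}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\title{Parabolic implosion and non-computable Julia sets in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Answering a question of Milnor, Braverman and Yampolsky proved that the filled
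Julia set of a polynomial in one variable is always computable. We show that
this fails in two variables, already for a polynomial skew product with
computable coefficients. The proof uses non-autonomous parabolic implosion to
do arithmetic: each passage through the eggbeater multiplies an integer by a
rational number, and the Lavaurs phase reveals the residue class of the result.

A variant of the construction gives an endomorphism of $\ptwo(\C)$, defined by
polynomials with integer coefficients, whose filled Julia set, Julia set and
small Julia set are all non-computable. As an application, the halting problem
for polynomial loops in two variables and the positivity problem for polynomial
recursive sequences are undecidable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Julia sets and computability}
A compact subset $E$ of $\C^k$ or $\mathbb P^k(\C)$ is \emph{computable} if some
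algorithm, given $j\in\N$, returns a finite set of points with coordinates in
$\Q(i)$ whose Hausdorff distance to $E$ is at most $2^{-j}$. The book
\cite{BY09} is a general reference.

In one variable, Braverman and Yampolsky found quadratic polynomials with
non-computable Julia sets \cite{BY06}, and then showed that the parameter can be
a computable number \cite{BY08}. These parameters are obtained by a limiting
procedure, and no example with algebraic coefficients seems to be known. Milnor
asked whether the \emph{filled} Julia set can be non-computable as well. The
answer is no: the filled Julia set of every polynomial is computable, given
access to the coefficients \cite{BY08}. The proof rests on Sullivan's theorem
and on the classification of periodic Fatou components.

These tools are missing in two variables, where wandering Fatou components exist
\cite{ABDPR16}. Boyd and Wolf \cite{BW25} began the study of computability in
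this setting, with positive results for Axiom~A polynomial skew products. To our
knowledge, the following two questions have remained open.
\begin{enumerate}
\item Is the filled Julia set of a polynomial endomorphism of $\C^2$ with
computable coefficients always computable?
\item Can a Julia set be non-computable when the map is defined over $\Q$, so
that no information can be hidden in the digits of its coefficients?
\end{enumerate}
We answer both questions in dimension two.

\subsection{Arithmetic by implosion and main results}
A polynomial map $F$ of $\C^2$ is \emph{regular} if it extends to a holomorphic
endomorphism of $\ptwo=\ptwo(\C)$ of degree at least $2$. Its filled Julia set
$K_F$ is the set of points with bounded orbit. We write $J_1(F)$ for the
complement of the Fatou set in $\ptwo$, and $J_2(F)$ for the support of the
measure of maximal entropy. We use the maximum norm on $\C^2$, and $B(P,\rho)$
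is the open ball for this norm. Finally, $\hcal\subset\N$ is the set of indices
of the Turing machines that halt on the empty input.

\begin{thm}\label{th:skew}
There exist a regular polynomial skew product $F(z,w)=(p(z),q(z,w))$ with
computable real coefficients, and computable sequences $P_\nu\in\Q^2$ and
$\rho_\nu\in\Q_{>0}$, such that
\[
B(P_\nu,\rho_\nu)\subset K_F\quad\text{if }\nu\notin\hcal,
\qquad
B(P_\nu,\rho_\nu)\cap K_F=\emptyset\quad\text{if }\nu\in\hcal.
\]
In particular, $K_F$ is not computable.
\end{thm}

The coefficients lie in the field generated over $\Q$ by finitely many numbers
$(\pi/\log\alpha)^2$, with $\alpha>1$ rational. If we give up the skew product
structure, we can remove these constants and reach the Julia sets too.

\begin{thm}\label{th:int}
There exist a regular polynomial map $F$ of $\C^2$ with integer coefficients,
and computable sequences $P_\nu,Q_\nu\in\Q^2$ and $\rho_\nu\in\Q_{>0}$, with the
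following properties.
\begin{enumerate}
\item If $\nu\notin\hcal$, then each of $B(P_\nu,\rho_\nu)$ and
$B(Q_\nu,\rho_\nu)$ is contained in $K_F$ and in a wandering Fatou component.
\item If $\nu\in\hcal$, then $B(P_\nu,\rho_\nu)\cap K_F=\emptyset$ and
$Q_\nu\in J_2(F)$.
\end{enumerate}
\end{thm}

A non-autonomous version of Lavaurs' theorem
\cite{Lav89} is due to Astorg and Bianchi \cite{AB26}. They follow an orbit
\begin{equation}\label{eq:na}
w_{k+1}=w_k+w_k^2+O(w_k^3)+\eps_k^2,
\qquad \eps_k\approx\frac\pi n+\frac{\pi\sigma_k}{n^2},
\end{equation}
through the eggbeater, and show that its phase at the exit is the average of the
$\sigma_k$ with weight $2\sin^2(\pi k/n)$. In our setting,
an arbitrary time-dependent perturbation acts on the phase only through
a similar weight, which vanishes to second order at both ends of the passage. In
particular, an error of size $\delta|w|^4$ at each step moves the phase by
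$O(\delta)$, however long the passage is. So we may design a piecewise
holomorphic model with many eggbeaters, and then replace it by a polynomial using
Runge's theorem, without losing track of the phases.

In the proof of Theorem \ref{th:skew}, $\eps_k$ is inversely proportional to the
current time. This regime is not covered by \cite{AB26}. It was studied by Astorg
and Boc Thaler \cite{ABT}, who discovered that an orbit entering at time $t$
leaves at time about $\alpha t$, and who also built orbits alternating between
two parabolic points. We take $\alpha$ rational and use the time as a counter.
The exit phase then gives the residue class of the new value of the counter, and
selects the next eggbeater. This realizes the generalized Collatz maps of Conway
\cite{Con72}, which can simulate any machine.

For Theorem \ref{th:int} we replace the profile of $\eps_k$ by
$\frac12(\frac1k+\frac1{n-k})$, which involves no transcendental constant. This
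passage is more elementary, since it decouples into two unperturbed parabolic
maps; see \cite{Viv} for the local dynamics of such germs. In exchange, the two
variables must drive each other in turn. To reach $J_2(F)$ we add a blender, a
device due to Bonatti and D\'iaz \cite{BD96} and adapted to endomorphisms of
$\ptwo$ in \cite{Duj17,Taf21}. The use of approximation theory to prescribe
orbits follows \cite{EL87}. All the dynamical estimates that we need are proved
below.

\subsection{Consequences}
In the following statements, $F$ is the map of Theorem \ref{th:int}.

\begin{coro}\label{cor:julia}
None of the sets $K_F$, $\partial K_F$, $J_1(F)$, $J_2(F)$ is computable. The
Lebesgue measure of $K_F$ is a non-computable real number.
\end{coro}

The next two statements concern programs made of one loop with no branching.
Termination on a given input is decidable for some special classes of polynomial
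loops \cite{HFG20}. As far as we know, it was not known to be undecidable in
general. For polynomial recursive sequences, see \cite{CMPPS20}.

\begin{coro}\label{cor:loop}
There is an integer $C$ such that no algorithm decides, given $(x,y)\in\Q^2$,
whether the loop
\[
\textup{\texttt{while} } x^2+y^2<C \textup{ \texttt{do} } (x,y)\leftarrow F(x,y)
\]
terminates.
\end{coro}

\begin{coro}\label{cor:pos}
There are a map $H\colon\Z^3\to\Z^3$ and a quadratic form $\Upsilon$, both given
by polynomials with integer coefficients, such that no algorithm decides, given
$v\in\Z^3$, whether $\Upsilon(H^k(v))>0$ for all $k\ge0$.
\end{coro}

Analytic maps that simulate Turing machines are known on non-compact spaces
\cite{KM99}, also with error correction \cite{GCB08}. Moore \cite{Moo98}
conjectured that this cannot be done on a compact space with a reasonable
encoding, and examples on spheres of high dimension were given in \cite{CMP22}.
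The restriction of $F$ to $\ptwo(\R)$ is an example on a compact surface, in
which the configurations are coded by open sets.

We make no attempt to bound the degrees of our maps. The construction says
nothing about question (2) in one variable, or about H\'enon maps.

\subsection{Structure of the paper}
Section \ref{s:prelim} collects the facts on machines and on polynomial
approximation that are common to both theorems. Section \ref{s:coord} introduces
the coordinate in which we follow an orbit through the eggbeater. Theorems
\ref{th:skew} and \ref{th:int} are proved in Sections \ref{s:skew} and
\ref{s:int}, and the corollaries in Section \ref{s:cor}.

\section{Preliminaries and notations}\label{s:prelim}

We use the following standard facts on a regular polynomial map $F$, see
\cite{BJ00}: the set $J_2(F)$ is non-empty and compact, and
\begin{equation}\label{eq:J2}
F^{-1}(J_2(F))=J_2(F),\qquad J_2(F)\subset\partial K_F\subset J_1(F).
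\end{equation}

\subsection{Conway maps}
The next lemma is a form of the results of Minsky and Conway \cite{Min67,Con72}.

\begin{lem}\label{l:conway}
There exist an integer $m\ge2$, a partition
$\{0,\dots,m-1\}=\rcal\sqcup\ecal\sqcup\tcal$ of the residues modulo $m$,
rational numbers $\alpha_r\ge2$ for $r\in\rcal$, and computable sequences of
positive integers $n_\nu,n'_\nu$ with residues in $\rcal$, such that:
\begin{enumerate}
\item if $n$ has residue $r\in\rcal$, then $g(n):=\alpha_rn$ is an integer;
\item if $\nu\notin\hcal$, then all the iterates of $n_\nu$ and $n'_\nu$ under
$g$ have residues in $\rcal$;
\item if $\nu\in\hcal$, then the orbit of $n_\nu$ reaches a residue in $\ecal$,
and that of $n'_\nu$ reaches a residue in $\tcal$.
\end{enumerate}
These properties persist if all the $n_\nu,n'_\nu$ are multiplied by a fixed
power of $m+1$.
\end{lem}

\begin{proof}
A register machine has finitely many states and finitely many registers with
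values in $\N$. In each non-final state it either increments a register, or tests
whether a register is zero and decrements it if not. It then moves to a new state,
which may depend on the result of the test. By \cite{Min67}, there is such a
machine which, started with $\nu$ in the first register and $0$ in the others,
reaches its final state if and only if $\nu\in\hcal$. Take two disjoint copies of
its set of states.

Attach distinct primes to the states and to the registers, and let $m$ be their
product. Code a configuration by the prime of its state, multiplied by the prime
of each register raised to the content of that register. The residue $r$ of a code
determines the state and the set of empty registers. So one step of the machine
multiplies the code by a rational number $a_r\ge1/m$ whose denominator divides
both $r$ and $m$. Let $\ecal$ (resp.\ $\tcal$) consist of the residues whose only
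state prime is that of the final state of the first (resp.\ second) copy. Put
$a_r=1$ for the residues that are not divisible by exactly one state prime. Let
$n_\nu$ and $n'_\nu$ code the initial configurations of the two copies.

Multiplication by $m+1$ preserves residues and commutes with the map just
defined. We can therefore take $\alpha_r=(m+1)^2a_r$, and the last assertion
follows too.
\end{proof}

These data are fixed from now on. We also fix an integer
$L\ge1+\max_r\alpha_r$ and set
\[
D_*:=\Big\{|\zeta|\le\Big(L+1-\frac1{2m}\Big)^{-1}\Big\},
\qquad
D_s:=\Big\{\Big|\frac1\zeta-L-\frac sm\Big|\le\frac1{3m}\Big\}
\quad(0\le s<m).
\]
These $m+1$ closed discs are pairwise disjoint, symmetric with respect to the
real axis, and contained in $\{|\zeta|<1/2\}$. A passage will take place in $D_*$
and end in one of the \emph{exit discs} $D_s$.

\subsection{Polynomial approximation}

\begin{defi}
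A \emph{block system} is a finite union $S$ of closed bidiscs, called blocks,
which is invariant under complex conjugation and in which two distinct blocks
have either disjoint first factors, or equal first factors and disjoint second
factors.
\end{defi}

\begin{lem}\label{l:runge}
Let $S$ be a block system, $A\subset\Q^2$ a finite subset of its interior, and
$\K$ a subfield of $\R$. Let $h$ be holomorphic near $S$ and commute with complex
conjugation. Assume that its Taylor coefficients of order at most $3$ at the
points of $A$ belong to $\K$. Then $h$ is a uniform limit on $S$ of polynomials
$f\in\K[x,y]$ such that $f-h$ vanishes to order at least $4$ at every point of
$A$.
\end{lem}

\begin{proof}
Approximate $h$ on each block by a Taylor polynomial. By Runge's theorem, given
finitely many disjoint closed discs, the indicator function of one of them is a
uniform limit of polynomials on their union. Using such cut-offs first in $y$,
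for the blocks with a given first factor, and then in $x$, we get a polynomial
$f$ close to $h$ on $S$. By symmetry we may replace its coefficients by their real
parts, and then by nearby rational numbers.

The Taylor coefficients of $h-f$ of order at most $3$ at the points of $A$ now
belong to $\K$, and are small by Cauchy's estimates. By the Chinese remainder
theorem there are polynomials in $\Q[x,y]$, depending only on $A$, for which one
of these coefficients is $1$ and the others are $0$. We add the corresponding
small linear combination to $f$.
\end{proof}

\begin{lem}\label{l:regular}
Let $F_0$ be a polynomial map of $\C^2$, let $R\ge1$, and let $U_0,V_0$ be monic
polynomials whose roots have modulus less than $R$. For every large $d$, the map
\[
F(x,y):=F_0(x,y)+\Big(U_0(x)\,(x/R)^{d-\deg U_0},\ V_0(y)\,(y/R)^{d-\deg V_0}\Big)
\]
is regular, and $\|F(P)\|\ge2\|P\|$ whenever $\|P\|\ge2R$. In particular
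$K_F\subset B(0,2R)$.
\end{lem}

\begin{proof}
The part of top degree is $(c_1x^d,c_2y^d)$ with $c_1c_2\neq0$, so $F$ is
regular. Let $d_0=\max(1,\deg F_0)$. If $\|P\|=|x|\ge2R$, then $|U_0(x)|\ge1$ and
the first coordinate of $F(P)$ has modulus at least
$(2^{d-\deg U_0-d_0}R^{-d_0}-C)|x|^{d_0}$, with $C$ independent of $d$. The case
$\|P\|=|y|$ is symmetric.
\end{proof}

Note that the added terms tend to $0$ on compact subsets of $B(0,R)$ as
$d\to\infty$.

\section{Approximate Fatou coordinates}\label{s:coord}

In this section we fix $\alpha>1$ and set $c:=\pi/\log\alpha$. All logarithms are
principal.

\subsection{The model and the coordinate $\theta$}
Our local model is the time-one map of the vector field $\dot z=-z^2$,
$\dot w=w^2+(c^2+\frac14)z^2$. Its second coordinate is
\[
M_\alpha(z,w):=\frac1{1+z}
\left(\frac{w+\frac z2+c^2z^2\tau(z)}{1-(w+\frac z2)\tau(z)}-\frac z2\right),
\qquad
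\tau(z):=\frac{\tan(c\log(1+z))}{cz}.
\]
We take this formula as a definition. Since $\tau(0)=1$, the function $M_\alpha$
is holomorphic near $\{0\}\times D_*$. Its Taylor coefficients at the origin
belong to $\Q(c^2)$, and
\[
M_\alpha(z,w)=w+w^2+\big(c^2+\tfrac14\big)z^2+O(\|(z,w)\|^3).
\]
Up to cubic terms, this is the recursion \eqref{eq:na} with
$\eps_k=(c^2+\frac14)^{1/2}z_k$.

\begin{defi}
We set
$\displaystyle\Psi(Z,\theta):=-\frac1Z\Big(\frac12+c\cot\theta\Big)$.
\end{defi}

Let $Z=1/z$ and $w=\Psi(Z,\theta)$, so that $w+z/2=-cz\cot\theta$. The addition
formula for the cotangent gives
\begin{equation}\label{eq:model}
M_\alpha(z,\Psi(Z,\theta))=\Psi\big(Z+1,\ \theta+c\log(1+z)\big).
\end{equation}
Thus $\theta$ goes from $0$ to $\pi$ while $Z$ is multiplied by $\alpha$. The next
lemma describes the effect of an additive perturbation on $\theta$. It is our
counterpart of the weight $\sin^2$ of \cite{AB26}.

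\begin{lem}\label{l:weight}
Assume that $Z\ne0$, $|\im\theta|\le1$ and $\sin\theta\ne0$. Let $\Delta\in\C$ be
such that $\gamma:=Z\Delta/c$ satisfies $|\gamma\sin\theta|\le1/10$. Then there
exists $\theta'$ with
\[
\Psi(Z,\theta')=\Psi(Z,\theta)+\Delta
\qquad\text{and}\qquad
|\theta'-\theta|\le2\,|\gamma\sin^2\theta|.
\]
\end{lem}

\begin{proof}
We have $|\sin\theta|,|\cos\theta|\le2$, so
$a:=\gamma\sin^2\theta/(1-\gamma\sin\theta\cos\theta)$ satisfies
$|a|\le\frac54|\gamma\sin^2\theta|\le\frac14$. Put $\theta'=\theta+\arctan a$.
The required bound holds, and
\[
\cot\theta'=\frac{\cot\theta-a}{1+a\cot\theta}=\cot\theta-\gamma.\qedhere
\]
\end{proof}

\subsection{The reference orbit}\label{ss:ref}
Fix $L'\ge L+2$. Given a large integer $t$ and $I\in[L+1,L']$, we set
\[
T:=\alpha(t-I)-t,\qquad k_*:=\lfloor T\rfloor-L,
\]
and, for $0\le k\le k_*$,
\[
\bar\theta_k:=c\log\frac{t+k}{t-I},\qquad d_k:=\min(k+I,\,T-k).
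\]
We have $t+k\le\alpha t$ and $L\le d_k\le\alpha t$, with $d_k\ge L+1$ for
$k<k_*$. Moreover $|d_{k+1}-d_k|\le1$ and $\sum_kd_k^{-2}\le1$. Until the end of
Section \ref{ss:passing}, implicit constants depend only on $\alpha,m,L,L'$.

\begin{lem}\label{l:ref}
There exists $\eta_0>0$ such that the following holds for all large $t$. Let
$0\le k\le k_*$, $|Z-t-k|\le1$, $|\theta-\bar\theta_k|\le\eta_0/t$, and
$w=\Psi(Z,\theta)$. Then
\begin{enumerate}
\item $|\sin\theta|\asymp d_k/t$ and $|w|\lesssim1/d_k$;
\item $w\in D_*$ if $k<k_*$;
\item $|1/w-(T-k_*)|\le\frac1{3m}$ if $k=k_*$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $t+T=\alpha(t-I)$, we have
\begin{equation}\label{eq:ends}
\bar\theta_k=c\log\Big(1+\frac{k+I}{t-I}\Big),
\qquad
\pi-\bar\theta_k=c\log\Big(1+\frac{T-k}{t+k}\Big).
\end{equation}
Hence $\sin\bar\theta_k\asymp d_k/t\ge1/t$, which gives (1) when $\eta_0$ is
small. In particular there is a constant $d_*\ge L+1$ such that $w\in D_*$
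whenever $d_k\ge d_*$.

Assume that $d_k<d_*$. Put $\hat\theta=\theta$ if $d_k=k+I$, and
$\hat\theta=\theta-\pi$ if $d_k=T-k$. Then $\hat\theta=O(1/t)$, and
\[
-\frac1w=\frac{Z\tan\hat\theta}{c+\frac12\tan\hat\theta}
=\frac{Z\hat\theta}c+O\Big(\frac1t\Big).
\]
By \eqref{eq:ends}, this differs from $k+I$ in the first case, and from $k-T$ in
the second, by at most $(\alpha+1)\eta_0/c+O(1/t)$. This error is at most
$\frac1{3m}$ for $\eta_0$ small and $t$ large. Both (2) and (3) follow.
\end{proof}

\section{Proof of Theorem \ref{th:skew}}\label{s:skew}

We first follow one passage through the eggbeater, and then connect finitely many
eggbeaters according to the map $g$. We keep the notation of Section
\ref{ss:ref}. Given $\kappa,\delta_0\in(0,1)$, consider a sequence
$(z_k,w_k)_{k\ge0}$, with $Z_k:=1/z_k$, such that
\begin{itemize}
\item[(a)] $|Z_k-t-k|\le\kappa$ and $|Z_{k+1}-Z_k-1|\le4/t^2$ for every $k$;
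\item[(b)] $|1/w_0+I|\le\kappa$;
\item[(c)] $|w_{k+1}-M_\alpha(z_k,w_k)|\le\delta_0\|(z_k,w_k)\|^4$ whenever
$w_k\in D_*$.
\end{itemize}

\subsection{Entering the eggbeater}

\begin{lem}\label{l:enter}
For $t$ large, there exists $\theta_0$ such that $w_0=\Psi(Z_0,\theta_0)$ and
$t|\theta_0-\bar\theta_0|\lesssim\kappa+1/t$.
\end{lem}

\begin{proof}
Put $W=-1/w_0$ and $\theta_0=\arctan\frac{cW}{Z_0-W/2}$. Then
$w_0=\Psi(Z_0,\theta_0)$. By (a) and (b) we have
$\theta_0=cI/t+O(\kappa/t+1/t^2)$, while $\bar\theta_0=cI/t+O(1/t^2)$.
\end{proof}

\subsection{Crossing and leaving the eggbeater}\label{ss:passing}

\begin{prop}\label{p:passage}
If $\kappa$ and $\delta_0$ are small enough and $t$ is large enough, depending
only on $\alpha,m,L,L'$, then $w_k\in D_*$ for $0\le k<k_*$, and
\[
\Big|\frac1{w_{k_*}}-L-(T-\lfloor T\rfloor)\Big|\le\frac1{3m}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{l:ref}, it suffices to find $\theta_0,\dots,\theta_{k_*}$ with
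\[
w_k=\Psi(Z_k,\theta_k)
\qquad\text{and}\qquad
e_k:=t|\theta_k-\bar\theta_k|\le\eta_0/2.
\]
Lemma \ref{l:enter} provides $\theta_0$. Assume that $\theta_0,\dots,\theta_k$
have been found, with $k<k_*$.

\smallskip\noindent\textbf{Step 1. The unperturbed step.}
Set $\tilde\theta=\theta_k+c\log(1+z_k)$. We have
$\bar\theta_{k+1}-\bar\theta_k=c\log(1+\frac1{t+k})$, so (a) gives
\[
t|\tilde\theta-\bar\theta_{k+1}|\le e_k+O(\kappa/t)\le\eta_0.
\]
By Lemma \ref{l:ref}, applied at $k$ and at $k+1$, we have $w_k\in D_*$ and
\[
\|(z_k,w_k)\|\lesssim\frac1{d_k},\qquad
|\Psi(Z_{k+1},\tilde\theta)|\lesssim\frac1{d_k},\qquad
|\sin\tilde\theta|\asymp\frac{d_k}t.
\]
By \eqref{eq:model} and (a),
\[
M_\alpha(z_k,w_k)=\frac{Z_{k+1}}{Z_k+1}\,\Psi(Z_{k+1},\tilde\theta)
=\Psi(Z_{k+1},\tilde\theta)+O\Big(\frac1{t^3d_k}\Big).
\]

\smallskip\noindent\textbf{Step 2. The perturbation.}
By (c) and Step 1, the difference $\Delta:=w_{k+1}-\Psi(Z_{k+1},\tilde\theta)$
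satisfies
\[
|\Delta|\lesssim\frac{\delta_0}{d_k^4}+\frac1{t^3d_k}.
\]
Hence $|Z_{k+1}\Delta\sin\tilde\theta|\lesssim d_k|\Delta|\lesssim\delta_0+t^{-3}$
is small, and Lemma \ref{l:weight} applies. It gives $\theta_{k+1}$ with
$w_{k+1}=\Psi(Z_{k+1},\theta_{k+1})$ and
\[
t|\theta_{k+1}-\tilde\theta|\lesssim t^2|\Delta|\,|\sin\tilde\theta|^2
\lesssim d_k^2|\Delta|\lesssim\frac{\delta_0}{d_k^2}+\frac1{t^2}.
\]

The two steps give $e_{k+1}\le e_k+C(\kappa/t+\delta_0/d_k^2+1/t^2)$. There are
at most $\alpha t$ steps, so summing yields
$e_{k+1}\le C'(\kappa+\delta_0+1/t)$, with $C'$ independent of $k$. This is at most
$\eta_0/2$ under our assumptions, and the induction is complete.
\end{proof}

\subsection{Construction of the skew product}
Choose an integer $\beta\ge2L+1$ such that $\alpha_r\beta\in\Z$ for every
$r\in\rcal$. For $r,s\in\rcal$, put
\[
I_{r,s}:=(\alpha_r-1)\beta+1-L-\frac sm\ \ge\ L+1.
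\]
Let $L'\ge L+2$ be an upper bound for these numbers. Fix $\kappa\in\Q_{>0}$ and
$\delta_0>0$ for which Proposition \ref{p:passage} holds with each of the
$\alpha_r$. Let $R:=m+1$, and let $D$ be a closed disc centered at $0$, of radius
less than $1$, such that all the $M_{\alpha_r}$ are holomorphic near
$D\times D_*$. For $r\in\rcal$ and $0\le s<m$ we define
\[
h(z,w):=
\begin{cases}
r+M_{\alpha_r}(z,w-r)&\text{on }D\times(r+D_*),\\
s-1/I_{r,s}&\text{on }D\times(r+D_s),\text{ if }s\in\rcal,\\
3R&\text{on }D\times(r+D_s),\text{ if }s\notin\rcal.
\end{cases}
\]
These bidiscs form a block system $S\subset B(0,R)$.

Apply Lemma \ref{l:runge} to $h$, with $A=\{0\}\times\rcal$ and with the field
$\K$ generated by the numbers $(\pi/\log\alpha_r)^2$. All the elements of $\K$ are
computable. Call $q_0$ the resulting polynomial, and apply Lemma \ref{l:regular}
with
\[
F_0=(z-z^2+z^3,\,q_0),\qquad U_0=z^4,\qquad V_0=\prod_{r\in\rcal}(w-r)^4.
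\]
For any prescribed $\delta>0$, we obtain a regular skew product $F=(p,q)$ over
$\K$ such that $K_F\subset B(0,2R)$, $|q-h|\le\delta$ on $S$, and $q-h$ vanishes
to order at least $4$ on $A$. By the Schwarz lemma, we can fix $\delta$ so small
that
\begin{enumerate}
\item[(i)] $|q-h|\le\delta_0\|(z,w-r)\|^4$ on $D\times(r+D_*)$;
\item[(ii)] $|1/(q-s)+I_{r,s}|\le\kappa$ on $D\times(r+D_s)$ if $s\in\rcal$;
\item[(iii)] $|q|\ge2R$ on $D\times(r+D_s)$ if $s\notin\rcal$.
\end{enumerate}

\subsection{End of the proof of Theorem \ref{th:skew}}
For small $z$ we have $|p(z)-z+z^2-z^3|\le|z|^4$, hence
$|1/p(z)-1/z-1|\le3|z|^2$. Let $t_0$ be a large integer. Consider an orbit
$(z_t,w_t)_{t\ge t_0}$ of $F$, indexed from $t_0$, with
$|1/z_{t_0}-t_0|\le\kappa/2$. By induction,
\[
\Big|\frac1{z_t}-t\Big|\le\frac\kappa2+\sum_{j\ge t_0}\frac4{j^2}\le\kappa
\qquad\text{for all }t\ge t_0.
\]
So $z_t\in D$, and condition (a) holds starting from any time $t\ge t_0$.

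Let $n$ be an integer with residue $r\in\rcal$. We say that the orbit
\emph{codes $n$ at time $t$} if
\[
I:=t-\beta-\frac nm\in[L+1,L']
\qquad\text{and}\qquad
\Big|\frac1{w_t-r}+I\Big|\le\kappa.
\]
Assume this, and let $s$ be the residue of $g(n)$. By (i), Proposition
\ref{p:passage} applies to the sequence $(z_{t+k},w_{t+k}-r)$, with
$\alpha=\alpha_r$ and
\[
T=\alpha_r\beta+\frac{g(n)}m-t.
\]
The fractional part of $T$ is $s/m$. So the orbit stays in $D\times(r+D_*)$ until
it lands in $D\times(r+D_s)$, at time $t+k_*$. If $s\notin\rcal$, it escapes to
infinity by (iii). If $s\in\rcal$, put $t'=t+k_*+1$. Since $k_*=T-L-s/m$, we have
\[
t'-\beta-\frac{g(n)}m=I_{r,s}.
\]
By (ii), the orbit codes $g(n)$ at time $t'$.

We may assume that all the $n_\nu$ of Lemma \ref{l:conway} are as large as we
wish. Let $r$ be the residue of $n_\nu$, and set
\[
t_0:=\Big\lceil\beta+\frac{n_\nu}m\Big\rceil+L+1,\qquad
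I:=t_0-\beta-\frac{n_\nu}m,\qquad
P_\nu:=\Big(\frac1{t_0},\,r-\frac1I\Big),\qquad
\rho_\nu:=\frac\kappa{4t_0^2}.
\]
Every orbit starting in $B(P_\nu,\rho_\nu)$ satisfies
$|1/z_{t_0}-t_0|\le\kappa/2$ and codes $n_\nu$ at time $t_0$. It stays in $S$
forever if $\nu\notin\hcal$, and escapes if $\nu\in\hcal$.

Finally, $\operatorname{dist}(P_\nu,K_F)$ is $0$ if $\nu\notin\hcal$ and is at
least $\rho_\nu$ otherwise. If $K_F$ were computable, we could evaluate this
distance within $\rho_\nu/3$ and decide $\hcal$, which is impossible.\qed

\section{Proof of Theorem \ref{th:int}}\label{s:int}

We again define a model $\Phi$ on a block system and approximate it. The model has
two parts: a network of gates, which iterates $g$, and a trap, whose real points
will belong to $J_2(F)$. In this section $R:=100+2m$, and all the blocks lie in
$B(0,R)$.

\subsection{The trap}\label{ss:trap}
Put $\zeta_\pm=(x+10)\pm i(y+10)$. On the closed bidisc of center $(-10,-10)$ and
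radius $5$, let $\Phi$ be the polynomial map
\[
\zeta_\pm\longmapsto\zeta_\pm^{10}\,(6-5\zeta_+\zeta_-).
\]
It has real coefficients in the coordinates $(x,y)$. Set
\[
\Theta(\varphi,\omega):=(-10,-10)+e^\omega(\cos\varphi,\sin\varphi),
\qquad
\sigma(\omega):=10\omega+\log(6-5e^{2\omega}).
\]
For $|\im\varphi|\le2$ and $\omega$ small, the point $\Theta(\varphi,\omega)$ lies
in this bidisc and
\[
\Phi(\Theta(\varphi,\omega))=\Theta(10\varphi,\sigma(\omega)).
\]
Note that $\sigma(0)=\sigma'(0)=0$.

Let $\varphi_*=\pi/4+5i$ and $P_*=\Theta(\varphi_*,0)$. We have $\|P_*\|<90$, and
both coordinates of $P_*$ have imaginary part of modulus greater than $50$. Write
$(\hat x,\hat y)=(x,y)-P_*$. Choose a closed disc $\Omega$ centered at $\varphi_*$,
of radius at most $1$, on which $\cos$ is univalent and
$|\sin\varphi-\sin\varphi_*|<1/2$. Choose $r_0\in(0,1)$ such that
$|\cos\varphi-\cos\varphi_*|\ge3r_0$ on $\partial\Omega$. A \emph{leaf} is a graph
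\[
\{\hat y=\ell(\hat x),\ |\hat x|<r_0\},
\qquad\text{with $\ell$ holomorphic and }|\ell|<1.
\]
By Rouch\'e's theorem, there is $\omega_0>0$ with the following property:
\begin{itemize}
\item[($*$)] if $\gamma$ is holomorphic near $\Omega$ and $|\gamma|\le\omega_0$,
then $\{\Theta(\varphi,\gamma(\varphi)):\varphi\in\Omega\}$ contains a leaf.
\end{itemize}
We take $\omega_0<1/100$ so small that $|\sigma'|\le1/4$ on
$\{|\omega|\le2\omega_0\}$.

We now place a blender near $P_*$. Let $\lambda=1/(4R)$. Choose points
$y_1,\dots,y_M$ of the closed unit disc such that every point of that disc is
within $\lambda/4$ of one of them. Choose $x_1,\dots,x_M$ and $\mu>0$ such that the
discs $\{|\hat x-x_j|\le4R\mu\}$ are disjoint and contained in
$\{|\hat x|<r_0\lambda/10\}$. In the coordinates $(\hat x,\hat y)$, define
\[
\Phi=\Phi_j:=\Big(\frac{\hat x-x_j}\mu,\frac{\hat y-y_j}\lambda\Big)
\quad\text{on}\quad
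S_j:=\{|\hat x-x_j|\le4R\mu,\ |\hat y-y_j|\le1\}.
\]
Thus $S_j\subset\overline B(P_*,2)$ and $\Phi_j(S_j)=\overline B(P_*,4R)$. On the
complex conjugates of the $S_j$, define $\Phi$ by reflection. The \emph{trap} is
the union of these $2M$ blocks and of the first bidisc.

\begin{prop}\label{p:trap}
Let $F$ be a regular polynomial map with real coefficients and with
$K_F\subset B(0,2R)$. If $\|F-\Phi\|\le\delta$ on the trap, with $\delta$ small
enough, then $\Theta(\varphi,\omega)\in J_2(F)$ for all $\varphi\in\R$ and
$\omega\in[-\omega_0,\omega_0]$.
\end{prop}

\begin{proof}
\textbf{Step 1. Every leaf meets $J_2(F)$.}
The map $F\circ\Phi_j^{-1}$ is $\delta$-close to the identity on $B(P_*,4R)$. So it
is injective on $B(P_*,7R/2)$, and the image of this ball contains
$\mathbb B:=B(P_*,3R)$. This defines an inverse branch
$G_j\colon\mathbb B\to S_j$ of $F$.

Let $\Lambda_0$ be a leaf, the graph of $\ell$. Choose $j$ with
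$|\ell(0)-y_j|\le\lambda/4$. By the Schwarz lemma,
$|\ell-\ell(0)|\le\lambda/5$ on $\{|\hat x|<r_0\lambda/10\}$. So the compact part
$\Lambda_0'$ of $\Lambda_0$ over $\{|\hat x-x_j|\le2\mu\}$ lies in $S_j$, and
$\Phi_j(\Lambda_0')$ is a graph over $\{|\hat x|\le2\}$ on which $|\hat y|\le1/2$.
By Rouch\'e's theorem, $F(\Lambda_0')$ contains a leaf $\Lambda_1$, and
$G_j(\Lambda_1)\subset\Lambda_0'$.

Repeating the argument, we find leaves $\Lambda_k$ and indices $j_k$ such that
$G_{j_1}\circ\dots\circ G_{j_k}$ sends $\Lambda_k$ into $\Lambda_0'$. We have
$J_2(F)\subset\mathbb B$. By \eqref{eq:J2}, the set
$G_{j_1}\circ\dots\circ G_{j_k}(\mathbb B)$ therefore meets both $\Lambda_0'$ and
$J_2(F)$. Its diameter tends to $0$, because the $G_j$ send $\mathbb B$ into a
fixed compact subset and so contract its Kobayashi metric uniformly. Hence the
compact sets $\Lambda_0'$ and $J_2(F)$ meet.

\smallskip\noindent\textbf{Step 2. Small discs grow into leaves.}
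The map $\Theta$ is a local biholomorphism, periodic in $\varphi$. So on
$\{|\im\varphi|\le2,\ |\omega|\le2\omega_0\}$ we can write
$F\circ\Theta=\Theta\circ\tilde F$, where
\[
\tilde F(\varphi,\omega)=(10\varphi,\sigma(\omega))+E(\varphi,\omega)
\]
and $E=O(\delta)$ is holomorphic and real at real points. By Cauchy's estimates,
$E$ is $O(\delta)$ in $C^1$ norm on $\{|\im\varphi|\le1,\ |\omega|\le\omega_0\}$.

A \emph{graph of radius $a$} is the graph of a holomorphic function $\gamma$ on a
disc of radius $a$ with real center, such that $\gamma$ is real at real points,
$|\gamma|\le\omega_0$ and $|\gamma'|\le1$. Along a graph of radius $a\le1$, the
derivative of the first coordinate of $\tilde F$ is within $1$ of $10$. The second
coordinate is bounded by $\omega_0/4+O(\delta)$, and its derivative by
$1/4+O(\delta)$. So the image of this graph contains a graph of radius $9a$.

Let $(\varphi,\omega)$ be as in the statement. Any neighbourhood of it contains a
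horizontal graph of some radius. Iterating and restricting, we obtain a graph of
radius $1$, and then one of radius $9$. Up to a translation by $2\pi\Z$, its center
is within $\pi$ of $\pi/4$, and then its domain contains $\Omega$. By ($*$) and
Step 1, some iterate of any neighbourhood of $\Theta(\varphi,\omega)$ meets
$J_2(F)$. We conclude by \eqref{eq:J2}, since $J_2(F)$ is closed.
\end{proof}

\subsection{The gates}
A \emph{gate} is a point of $\Z^2$ at which one of the coordinates $x,y$ is
declared \emph{incoming} and the other \emph{outgoing}. We write $\xi$ and $\eta$
for the incoming and outgoing coordinates, centered at the gate. For
$b\in\{0,1\}$ and $r\in\rcal$, we use the following gates.
\[
\begin{array}{l|c|c|c}
\text{type}&\text{position}&\text{incoming coordinate}&\text{multiplier }\alpha\\
\hline
\text{reading}&(b,\ 2r+b)&x&1\\
\text{multiplying}&(b,\ 2r+1-b)&y&\alpha_r\\
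\text{final}&(b,\ -1)&y&\text{none}
\end{array}
\]
On the \emph{central block} $\{\xi\in D_*,\ \eta\in D_*\}$ of a gate we set
\[
\Phi(\xi,\eta):=\Big(\frac\xi{1+\alpha\xi},\ \frac\eta{1-\eta}\Big),
\]
except that the first entry is replaced by $0$ at a final gate. At a reading gate,
$w=(\eta-\xi)/2$ and $\eps=(\eta+\xi)/2$ satisfy $w\mapsto w+w^2+\eps^2$ up to cubic
terms. This is the second profile mentioned in the introduction.

Each gate also has $m$ \emph{exit blocks} $\{\xi\in D_*,\ \eta\in D_s\}$. Most of
them have a \emph{next gate}:
\begin{itemize}
\item for a reading gate on $\{x=b\}$, it is the multiplying gate $(b,2s+1-b)$ if
$s\in\rcal$, and the final gate $(b,-1)$ if $s\in\tcal$;
\item for a multiplying gate $(b,j)$, it is the reading gate $(1-b,j)$.
\end{itemize}
The next gate lies on the line $\{\xi=0\}$, and the roles of $x$ and $y$ are
exchanged there. If $(\xi',\eta')$ are its coordinates, we define $\Phi$ on the
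exit block by
\begin{equation}\label{eq:jump}
\frac1{\xi'\circ\Phi}=L+1,\qquad
\frac1{\eta'\circ\Phi}=\frac1\xi+\frac{\alpha s}m-1.
\end{equation}
On the exit blocks of a reading gate with $s\in\ecal$, we set $\Phi(x,y)=(x,3R)$.
On those of a final gate, we set $\Phi=\Theta(0,0)$. All these maps are holomorphic
near their blocks, by the choice of $L$. Together with the trap, the central and
exit blocks form a block system $S$.

Put $U(x)=x(x-1)$ and $V(y)=\prod_{j=0}^{2m-1}(y-j)$. Whenever a block meets a line
$\{x=b\}$, the first coordinate of $\Phi$ is $x+O((x-b)^2)$ on that block. The same
holds for the second coordinate and the lines $\{y=j\}$, $0\le j<2m$. Hence
\[
\Phi=(x+U(x)^2h_1,\ y+V(y)^2h_2),
\]
where $h_1,h_2$ are holomorphic near $S$, commute with conjugation, and have
rational Taylor coefficients at the gates. We approximate $h_1$ and $h_2$ by Lemma
\ref{l:runge}, with $\K=\Q$ and with $A$ the set of gates. We then apply Lemma
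\ref{l:regular} with $U_0=U^4$ and $V_0=(y+1)^2V^4$. For any $\delta>0$, this gives
a regular map $F$ with rational coefficients such that $K_F\subset B(0,2R)$ and
\begin{equation}\label{eq:FPhi}
F-\Phi=(U(x)^2E_1,\ V(y)^2E_2),
\end{equation}
where $|E_1|,|E_2|\le\delta$ on $S$, and $E_1,E_2$ vanish to order at least $2$ at
the gates.

\subsection{Passing through a gate}
Let $\kappa=1/(4m)$. For a gate $\Gamma$ and an integer $n\ge m$, define the box
\[
\bcal(\Gamma,n):=\Big\{\frac1\xi=L+1+u,\quad\frac1\eta=L+\frac nm+v
\ :\ |u|<\frac\kappa4,\ |v|<\kappa\Big\}.
\]
Write $n=mN+s$ with $0\le s<m$.

\begin{prop}\label{p:gate}
If $\delta$ is small enough, independently of $n$, then the orbit of every point
of $\bcal(\Gamma,n)$ lies in the central block of $\Gamma$ at times $0,\dots,N-1$,
and in the exit block of index $s$ at time $N$. If this block has a next gate
$\Gamma'$ and $\alpha n$ is an integer, then $F^{N+1}$ maps $\bcal(\Gamma,n)$ into
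the part $\{|u|<\kappa/8,\ |v|<\kappa/2\}$ of $\bcal(\Gamma',\alpha n)$.
\end{prop}

\begin{proof}
Let $(\xi_k,\eta_k)$ be the orbit, and put $X_k=1/\xi_k$, $Y_k=1/\eta_k$ and
$a_k=|\xi_k|^2+|\eta_k|^2$. Assume first that $\Gamma$ is not final. By
\eqref{eq:FPhi} and the Schwarz lemma, in the central block the two coordinates of
$F-\Phi$ are $O(\delta a_k\xi_k^2)$ and $O(\delta a_k\eta_k^2)$. Hence
\begin{equation}\label{eq:XY}
X_{k+1}=X_k+\alpha+O(\delta a_k),\qquad Y_{k+1}=Y_k-1+O(\delta a_k).
\end{equation}
Suppose that, for all $k$ up to some $k_1<N$,
\begin{equation}\label{eq:boot}
|X_k-X_0-\alpha k|\le\frac1{12m},\qquad|Y_k-Y_0+k|\le\frac1{12m}.
\end{equation}
For these $k$ we then have $|X_k|\ge L+1+k-\frac1{3m}$ and
$|Y_k|\ge L+N-k-\frac1{3m}$. So the points $(\xi_k,\eta_k)$ are in the central
block, and $\sum_{k\le k_1}a_k$ is bounded by an absolute constant. By
\eqref{eq:XY}, the left-hand sides of \eqref{eq:boot} are $O(\delta)$ at time
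$k_1+1$. By induction, they are $O(\delta)$ up to time $N$. In particular
$\xi_N\in D_*$ and
\[
\Big|Y_N-L-\frac sm\Big|\le\kappa+\frac1{12m}=\frac1{3m},
\]
that is, $\eta_N\in D_s$.

At a final gate, the equation for $Y_k$ in \eqref{eq:XY} is unchanged, and
$\xi_{k+1}=O(\delta a_k)$. So $\xi_{k+1}\in D_*$ and $|\xi_{k+1}|^2\le a_k/2$, which
gives
\[
\sum_{k\le k_1}a_k\le2|\xi_0|^2+2\sum_{k\le k_1}|\eta_k|^2.
\]
The same induction, with only the second inequality of \eqref{eq:boot}, applies.

It remains to take the last step. By \eqref{eq:jump} and \eqref{eq:FPhi}, the point
at time $N+1$ satisfies $1/\xi'=L+1+O(\delta)$ and
\[
\frac1{\eta'}=X_N+\frac{\alpha s}m-1+O(\delta)=L+\frac{\alpha n}m+u+O(\delta).
\]
In the coordinates of the two boxes, $F^{N+1}$ thus reads
$(u,v)\mapsto(O(\delta),\,u+O(\delta))$, as required.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:int}}
Fix $\delta$ so small that Propositions \ref{p:trap} and \ref{p:gate} apply to $F$.
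We also require that $F$ sends the exit blocks on which $\Phi=(x,3R)$ outside
$B(0,2R)$, and the real points of the exit blocks of the final gates into
$\Theta(\R\times[-\omega_0,\omega_0])$.

Let $\Gamma$ be a reading gate, and let $n\ge m$ have residue $s$. By Proposition
\ref{p:gate}, the box $\bcal(\Gamma,n)$ evolves in one of three ways.
\begin{itemize}
\item If $s\in\rcal$, it goes through a multiplying gate with multiplier
$\alpha_s$, and then into $\bcal(\Gamma'',g(n))$ for a reading gate $\Gamma''$,
without leaving $S$.
\item If $s\in\ecal$, it leaves $B(0,2R)$. So it is disjoint from $K_F$.
\item If $s\in\tcal$, it goes through a final gate. Its real points then belong to
$J_2(F)$, by Proposition \ref{p:trap} and \eqref{eq:J2}.
\end{itemize}
Fix a reading gate $\Gamma_0$, and arrange that $n_\nu,n'_\nu\ge m$ in Lemma
\ref{l:conway}. Let $P_\nu$ and $Q_\nu$ be the points $u=v=0$ of
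$\bcal(\Gamma_0,n_\nu)$ and $\bcal(\Gamma_0,n'_\nu)$. They are rational, and the
balls of radius $\rho_\nu:=\frac\kappa8(L+n_\nu+n'_\nu)^{-2}$ around them lie in
these boxes. This proves (2), and the inclusion in $K_F$ in (1).

Let $\nu\notin\hcal$ and let $\bcal$ be one of the two boxes. It lies in the Fatou
set. We show that its component is wandering, by the argument of \cite{ABDPR16}. In
the coordinates $(u,v)$, each transition of Proposition \ref{p:gate} maps a bidisc
into the concentric bidisc of half its size. So it contracts the Kobayashi metric by
a factor at least $2$. Moreover the iterates of $g$ tend to infinity. Hence a
subsequence $F^{k_j}$ converges on $\bcal$ to a constant $P_\infty$, which has
coordinates $\eta=0$ and $|1/\xi-L-1|\le\kappa/8$ at some reading gate. The line
$\{\eta=0\}$ is invariant, and the first equation in \eqref{eq:XY} holds on it. So
the orbit of $P_\infty$ converges to the gate, and $P_\infty$ is not periodic.

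Suppose that $F^l(\bcal)$ and $F^{l+l'}(\bcal)$ lie in the same Fatou component,
with $l'\ge1$. The maps $F^{k_j-l}$ tend to $P_\infty$ on the open set
$F^l(\bcal)$, hence on the whole component. For $P\in\bcal$ we get
$F^{l'}(P_\infty)=\lim_jF^{k_j-l}(F^{l+l'}(P))=P_\infty$, a contradiction.

It remains to clear denominators. The gate $\Gamma_0\in\Z^2$ is a fixed point of $F$
at which the differential is the identity. Let $a$ be a common denominator of the
coefficients of $F$. Then $P\mapsto a^{-1}(F(\Gamma_0+aP)-\Gamma_0)$ has integer
coefficients. This rational affine conjugacy preserves all the conclusions.\qed

\section{Proof of Corollaries \ref{cor:julia}--\ref{cor:pos}}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{cor:julia}]
The set $K_F$ is handled as in Theorem \ref{th:skew}. Let $E$ be one of the other
three sets. By Theorem \ref{th:int} and \eqref{eq:J2}, we have $Q_\nu\in E$ if
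$\nu\in\hcal$, and $B(Q_\nu,\rho_\nu)\cap E=\emptyset$ otherwise. The points $Q_\nu$
lie in the bounded set $K_F$, near which the Euclidean and Fubini--Study distances
are comparable. So an algorithm for $E$ would decide $\hcal$.

Choose a rational $R'>0$ such that $\|F(P)\|\ge2\|P\|$ for $\|P\|\ge R'$. The compact
sets $K_k:=\{\|F^k\|\le R'\}$ decrease to $K_F$. They are semi-algebraic over $\Q$,
and their boundaries have measure zero. By Tarski's theorem, we can decide whether a
dyadic cube meets $K_k$ or is contained in it. So the volumes of the $K_k$ are
computable, uniformly in $k$. If the volume of $K_F$ were computable, then given
$\nu$ we could find $k$ such that
\[
\operatorname{vol}(K_k\setminus K_F)<\operatorname{vol}B(P_\nu,\rho_\nu).
\]
For this $k$, we have $\nu\notin\hcal$ if and only if
$B(P_\nu,\rho_\nu)\subset K_k$. This inclusion is decidable, again by Tarski's
theorem, and we have a contradiction.
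\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loop}]
Take an integer $C$ such that $|x|^2+|y|^2<C$ on $K_F$. The loop terminates on the
input $P_\nu$ if and only if $P_\nu\notin K_F$, that is, if and only if
$\nu\in\hcal$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pos}]
Let $d$ be the degree of $F$ and let $C$ be as above. Set
\[
H(X,Y,Z):=\big(Z^dF(X/Z,Y/Z),\,Z^d\big),\qquad \Upsilon:=CZ^2-X^2-Y^2.
\]
Write $P_\nu=(X/Z,Y/Z)$ with $v=(X,Y,Z)\in\Z^3$ and $Z>0$. Then
$\Upsilon(H^k(v))>0$ for all $k$ if and only if the loop does not terminate on
$P_\nu$.
\end{proof}

\end{document}
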